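\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{CONSTR}[THM]{Construction}
\newtheorem{RMK}[THM]{Remark}
\numberwithin{equation}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\scr}{\mathcal}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\id}{\mathrm{id}}

\title[Aspherical Lagrangians without Spin structures]{The Audin conjecture for aspherical Lagrangians\\ without Spin structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
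We prove that a closed aspherical Lagrangian in $\bb C^n$ has minimal Maslov number $2$ if it is orientable, and $1$ if it is not. In the orientable case, a finite cover splits off a circle up to homotopy. This removes the Spin and orientability hypotheses from the theorem of Fukaya and Irie. The argument also applies to some manifolds which are not aspherical: it proves a conjecture of Greene and Lobb on Lagrangian embeddings of $S^1\times(T^d\#T^d)$ for all even $d$, and it excludes orientable connected sums of aspherical manifolds in even dimensions. We absorb the obstructions to gradings and orientations into a twisted group algebra, and use this algebra as coefficients for an obstruction theory in microlocal sheaves. No holomorphic curves are needed.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

In 1988, Audin \cite{Au88} asked whether every Lagrangian torus in $\bb C^n$ carries a loop of Maslov index $2$. This was confirmed for $n=2$ by Viterbo \cite{Vi90} and Polterovich \cite{Po91}, for monotone tori by Buhovsky \cite{Bu10} and Fukaya--Oh--Ohta--Ono \cite{FOOO09}, and for all tori by Cieliebak and Mohnke \cite{CM18}. It has long been understood that the relevant property of the torus is its asphericity. Damian \cite{Da12} treated all \emph{monotone} aspherical Lagrangians, using Floer theory on the universal cover. Without monotonicity, the strongest result we know is the one outlined by Fukaya \cite{Fu06} and proved by Irie \cite{Ir20}: an \emph{oriented, Spin}, aspherical Lagrangian has a loop of Maslov index $2$ whose centralizer has finite index in the fundamental group.

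The extra hypotheses come from the method. The moduli spaces of disks are counted virtually, in characteristic zero, and so they have to be oriented. As far as we know, the question has remained open for general aspherical Lagrangians that are not Spin, or not orientable. Even less is known beyond the aspherical case. Greene and Lobb \cite[Conj.~1.3]{GL24}, motivated by inscription problems for Jordan curves, conjectured that the circle factor has Maslov index $2$ in every Lagrangian embedding
\begin{equation}\label{eq:GL}
 S^1\times(T^d\#T^d)\hookrightarrow\bb C^{d+1},\qquad d\ge2.
\end{equation}
They deduced the case $d=2$, the only aspherical one, from the theorem of Fukaya and Irie.

For signs in characteristic other than $2$, we follow Bonciocat's treatment of gradings and orientations in real Heegaard Floer theory \cite[\S5]{Bo26}. There, no brane structure is chosen on either Lagrangian. The obstructions are classes on the pathspace $\scr P$ of the pair, and the obstruction to orientations separates into a \emph{primary} part, detected on $\pi_2\scr P$, and a \emph{secondary} part, which is a $2$-cocycle $\xi$ on $\pi_1\scr P$. If the primary part vanishes, then $\xi$ need not vanish: following an idea of Rezchikov \cite{Re19}, one takes coefficients in the group algebra of $\pi_1\scr P$ twisted by $\xi$. For the pair consisting of a Lagrangian $L\subset T^*\bb R^n$ and a cotangent fiber, the pathspace is homotopy equivalent to $L$. Thus the primary obstruction vanishes automatically when $L$ is aspherical.

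In this paper, we work with sheaves on $\bb R^n\times S^1$, whose stalks play the role of the Floer complexes of $L$ with the cotangent fibers. We show that
\begin{list}{$\cdot$}{}
\item the twisted group algebra of $\pi_1L$, graded by the Maslov index, defines a microlocal sheaf $X$ along a Legendrian lift of $L$, without any brane structure on $L$;
\item the obstructions to representing $X$ by an actual sheaf lie in $\Ext^2(X,X)$, and the first nonzero one is central when the odd $\Ext$ groups vanish;
\item if $\Ext^{-1}(X,X)=0$, some obstruction must be nonzero, since $L$ can be translated off itself.
\end{list}
For aspherical $L$, a nonzero central element of degree $2$ in the twisted group algebra is exactly what is needed. The argument works over any field, including $\bb F_2$, where only the twist by the grading is visible.

The analytic input is the doubling construction of Guillermou \cite{Gu23}, in the generality provided by Nadler--Shende \cite{NS20} and Kuo--Li \cite{KL22}, together with Tamarkin's translation maps \cite{Ta18}. Asano and Ike \cite{AI23} applied doubling to circle-valued lifts of rational Lagrangians, in order to bound displacement energies. Ike and Kuwagaki \cite{IK23} developed sheaf quantization over Novikov rings, with an analogue of bounding cochains, and our obstruction classes should be compared with the curvature in their theory. The idea that a nonzero curvature term gives a central element of a group algebra appears, for monotone Lagrangians, in \cite{Da12}.

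\subsection{Precise formulation of the main results}

\textsc{Setup.} Throughout the paper:
\begin{list}{$\cdot$}{}
\item $L\subset\bb C^n$ is a closed, connected, smoothly embedded Lagrangian, with $n\ge2$. We write $\pi=\pi_1L$, and $p:\tilde L\to L$ for the universal cover.
\item $\mu:\pi\to\bb Z$ is the Maslov class, whose reduction mod $2$ is $w_1(L)$. The \emph{minimal Maslov number} $N_L\ge0$ is the generator of its image.
\item $\Omega L$ is the based loop space, and $\Omega_gL$ is the component of $g\in\pi$.
\end{list}

\begin{THM}[Main result]\label{thm:main}
Suppose that $L$ is aspherical.
\begin{list}{$\cdot$}{}
\item If $L$ is not orientable, then $N_L=1$.
\item If $L$ is orientable, then there is $g\in\pi$ with $\mu(g)=2$ whose centralizer has finite index. In particular $N_L=2$, and a finite cover of $L$ is homotopy equivalent to a product with a circle.
\end{list}
\end{THM}

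For manifolds which are not aspherical, the group algebra is replaced by the Pontryagin ring.

\begin{THM}\label{thm:loop}
Suppose that $L$ is orientable and that $H_i(\Omega L;\bb F_2)=0$ for all odd $i$. Then the center of $H_*(\Omega L;\bb F_2)$ contains a nonzero element of the form
\[ z=\sum_{g\in\pi}z_g,\qquad z_g\in H_{\mu(g)-2}(\Omega_gL;\bb F_2). \]
\end{THM}

\begin{THM}[Connected sums]\label{thm:sum}
Let $d\ge4$ be even. Let $K$ be a connected sum of at least two $d$-manifolds, each either closed, oriented and aspherical, or equal to $S^1\times S^{d-1}$, with at least one of the first kind. In every Lagrangian embedding $T^r\times K\hookrightarrow\bb C^{r+d}$, some loop in the factor $T^r$ has Maslov index $2$. In particular, $K$ itself has no Lagrangian embedding in $\bb C^d$.
\end{THM}

\begin{COR}\label{cor:GL}
The conjecture of Greene and Lobb holds for all even $d$: in every Lagrangian embedding \eqref{eq:GL}, the circle factor, suitably oriented, has Maslov index $2$.
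\end{COR}

Finally, the method restricts $N_L$ under a hypothesis on $\pi_2$ alone.

\begin{THM}\label{thm:pi2}
Let $k$ be a field with $\pi_2(L)\otimes k=0$. If $\operatorname{char}k\neq2$, assume also that $\tilde L$ is Spin. Then $1\le N_L\le n$.
\end{THM}

\begin{RMK}
The Maslov class was known to be nonzero for Spin Lagrangians with $H^2(L;\bb Q)=0$ \cite{FOOO09}. We also recall work of Shuhao Li, using string topology, which proves this for Spin Lagrangians with $\pi_2L=0$. In {\sc Thm.~\ref{thm:pi2}}, the manifold $L$ itself need not be Spin or orientable.
\end{RMK}

\begin{RMK}
Two things are not proved here. The conjecture of Greene and Lobb remains open for odd $d$, cf.~{\sc\S\ref{sec:odd}}. Also, in the Spin case Fukaya and Irie show that their loop bounds positive area, and we do not keep track of areas.
\end{RMK}

\subsection{Outline of the paper}
In {\sc\S\ref{sec:sheaves}}, we lift $L$ to a Legendrian, state the results from microlocal sheaf theory that we use, and prove two vanishing results for translation maps. In {\sc\S\ref{sec:twist}}, we construct two twisted local systems and compute their $\Ext$ algebras. The obstruction theory is developed in {\sc\S\ref{sec:obs}}, and the theorems above are deduced in {\sc\S\ref{sec:prf}}. We give examples in {\sc\S\ref{sec:ex}}, and discuss odd-dimensional connected sums in {\sc\S\ref{sec:odd}}.

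\section{Legendrian lifts and translation maps}\label{sec:sheaves}

In this section, we set up the category of sheaves in which the argument takes place. Fix a field $k$. We write $\Sh(N)$ for the stable $\infty$-category of sheaves of unbounded complexes of $k$-vector spaces on a manifold $N$. The mapping complex is denoted $\Hom$, and its cohomology groups are $\Ext^j$. We write $\ms(F)\subset T^*N$ for the microsupport, and $\ms^\infty(F)$ for its image in the cosphere bundle $S^*N$. The microsupport estimates and the Morse lemma of \cite{KS90} hold in this generality, by \cite{RS18}.

\subsection{The Legendrian}
Our conclusions depend only on the manifold $L$ and the class $\mu$, so we may move $L$ by a Lagrangian isotopy.

\begin{CONSTR}\label{constr:lift}
Identify $\bb C^n$ with $T^*\bb R^n$, with Liouville form $\lambda=\zeta\cdot dx$. After replacing $L$ by the graph of a small closed $1$-form in a Weinstein neighborhood, the periods of $\lambda|_L$ are rational, so they lie in $a\bb Z$ for some $a>0$. Put $S^1=\bb R/a\bb Z$, and choose $f:L\to S^1$ with $df=\lambda|_L$.

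Choose a closed ball $B\subset\bb R^n$ whose interior contains the projection of $L$. Regard $B$ as a subset of a flat torus $M=\bb R^n/R\bb Z^n$, with $R$ so large that
\begin{equation}\label{eq:disp}
 B\cap(B+v_0)=\varnothing\quad\text{in $M$, for some }v_0\in\bb R^n.
\end{equation}
Put $N=M\times S^1$, with coordinates $(x,t;\zeta,\sigma)$ on $T^*N$. The rays through the covectors
\[ \big(x,-f(x,\zeta);\zeta,1\big),\qquad (x,\zeta)\in L, \]
form a compact Legendrian $\Lambda\subset S^*N$, diffeomorphic to $L$. For $c\in\bb R/a\bb Z$, let $\Lambda_c$ be its translate by $c$ in the $t$-direction. Since $L$ is embedded, the $\Lambda_c$ are pairwise disjoint.

We put $\Lambda$ in the usual general position: it is real analytic, and $\Lambda\to M$ has finite fibers. This is achieved by a $C^\infty$-small Legendrian perturbation. Indeed, having finite local multiplicities is an open and dense condition on Lagrangian projections, because function germs of infinite Milnor number have infinite codimension; and closed Legendrians can be approximated by analytic ones \cite[Ch.~6]{CE12}. A small perturbation of $\Lambda$ is again the lift of an embedded Lagrangian, isotopic to $L$.

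Let $\Phi\subset N$ be the image of $\Lambda$. It meets each circle $\{x\}\times S^1$ in a finite set. Finally, choose $C>0$ with $|\zeta|<C\sigma$ on $\Lambda$, and put
\[ Z=\{|\zeta|\le C\sigma\}\subset T^*N,\qquad \Gamma=\{(v,u):u>C|v|\}\subset\bb R^n\times\bb R. \]
Every nonzero covector in $Z$ is positive on every vector in $\Gamma$.
\end{CONSTR}

\subsection{Translation maps}
For $w\in\bb R^{n+1}$, let $T_w$ be the pushforward along translation by $w$. For $u\in\bb R$, we abbreviate $T_{(0,u)}$ to $T_u$; note that $T_a=\id$. We recall Tamarkin's maps $F\to T_wF$.

Given a compact convex set $P$ with an affine map $\iota:P\to\bb R^{n+1}$, let
\[ F^P=q_*\alpha^*F, \]
where $\alpha,q:N\times P\to N$ are given by $\alpha(y,w)=y-\iota(w)$ and $q(y,w)=y$. For a single point $w$, this is $T_wF$. An inclusion $P'\subset P$ induces a restriction map $F^P\to F^{P'}$.

\begin{LEM}\label{lem:tau}
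Suppose that $\ms(F)\subset Z$. For $w\in\Gamma$, the restriction $F^{[0,w]}\to F$ is an isomorphism. The resulting natural maps
\[ \tau_w:F\cong F^{[0,w]}\longrightarrow T_wF \]
satisfy $\tau_{w+w'}=T_w(\tau_{w'})\circ\tau_w$.
\end{LEM}

\begin{proof}
By proper base change, the stalk of $F^{[0,w]}$ at $y$ is the complex of sections of $F$ over the segment from $y-w$ to $y$. A line in the direction $w$ is non-characteristic for $F$, and the pullback of $F$ to it has microsupport in the non-negative covectors. By the Morse lemma, sections of such a sheaf over a compact interval are determined by the stalk at the upper endpoint. This proves the first claim.

For the second, take $P=\{0\le r'\le r\le1\}$ and $\iota(r,r')=rw+r'w'$. This triangle is fibered over the edge $r'=0$, by segments starting on that edge in the direction $w'$. The first claim and base change give $F^P\cong F^{[0,w]}\cong F$. Now restrict $F^P$ to the vertex $(1,1)$ through each of the other two edges. One restriction gives $\tau_{w+w'}$, and the other gives $T_w(\tau_{w'})\circ\tau_w$.
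\end{proof}

We write $\tau_u=\tau_{(0,u)}$ for $u>0$. The next statement is the only place where we use that $L$ lies in $\bb C^n$, rather than in the cotangent bundle of a torus.

\begin{PROP}\label{prop:torsion}
If $\ms(F)\subset Z$ and $F$ is supported in $B\times S^1$, then $\tau_u:F\to T_uF$ is zero for $u>2C|v_0|$.
\end{PROP}

\begin{proof}
We have $(0,u)=(v_0,u/2)+(-v_0,u/2)$, and both terms lie in $\Gamma$. Hence $\tau_u$ factors through $T_{(v_0,u/2)}F$. By \eqref{eq:disp}, the support of this sheaf is disjoint from that of $F$.
\end{proof}

\subsection{Microlocalization and doubling}
Let $\mu\mathrm{sh}_\Lambda$ be the sheaf of $k$-linear stable categories on $\Lambda$ formed by microlocal sheaves supported on $\Lambda$ (the Kashiwara--Schapira stack). Write $\scr D$ for its category of global sections.

\begin{DEF}
Let $\scr S\subset\Sh(N)$ be the full subcategory of sheaves $F$ supported in $B\times S^1$, such that $\ms^\infty(F)$ lies in a finite union of the $\Lambda_c$. For $c\in\bb R/a\bb Z$, let
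\[ m_c:\scr S\to\scr D \]
send $F$ to the microlocalization of $T_{-c}F$ along $\Lambda$.
\end{DEF}

The functor $m_c$ is exact, we have $m_cT_u=m_{c-u}$, and $m_cF=0$ if and only if $\ms^\infty(F)$ misses $\Lambda_c$. For a fixed finite union $\Lambda'$ of translates, the objects of $\scr S$ with $\ms^\infty\subset\Lambda'$ are closed under colimits, and the functors $m_c$ preserve these colimits \cite{NS20,KL22}. We use two further results.

\begin{THM}[Sato triangle, {\cite{Gu23,Ku23,KL22}}]\label{thm:sato}
Let $F,G\in\scr S$, with $\ms^\infty(F)\subset\bigcup_{c\in I}\Lambda_c$ and $\ms^\infty(G)\subset\bigcup_{c\in J}\Lambda_c$ for finite sets $I,J$. Put $V(u)=\Hom(F,T_uG)$, with the maps $V(u)\to V(u')$ induced by $\tau_{u'-u}$. Call $u$ \emph{critical} if its class mod $a$ lies in $I-J$.
\begin{enumerate}
\item[\sc i.] If $(u,u']$ contains no critical value, then $V(u)\to V(u')$ is an isomorphism.
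\item[\sc ii.] For every $u$ and all small $\epsilon>0$, there is an exact triangle
\[ V(u-\epsilon)\longrightarrow V(u)\longrightarrow\bigoplus_{c\in I}\Hom(m_cF,m_{c-u}G), \]
natural in $F$ and $G$, whose second map is microlocalization.
\end{enumerate}
\end{THM}

\begin{THM}[Doubling, {\cite{Gu23,NS20,KL22}}]\label{thm:dbl}
There is $\delta_0>0$ such that for $0<\delta<\delta_0$ there is an exact functor $W_\delta:\scr D\to\scr S$ with the following properties:
\begin{enumerate}
\item[\sc i.] $\ms^\infty(W_\delta X)\subset\Lambda_0\cup\Lambda_\delta$, and $W_\delta X$ is supported in $\Phi_\delta:=\bigcup_{0\le u\le\delta}(\Phi+(0,u))$;
\item[\sc ii.] there are natural isomorphisms $m_0W_\delta X\cong X$ and $m_\delta W_\delta X\cong X[-1]$.
\end{enumerate}
\end{THM}

\begin{RMK}
The functor $W_\delta$ is obtained by gluing. Locally on $N$, the object $X$ is represented by a sheaf $F$, and $W_\delta X$ is the fiber of $\tau_\delta:F\to T_\delta F$. Both properties are read off from this formula. The model case is $F=k_{[0,\infty)}$ on $\bb R$, with fiber $k_{[0,\delta)}$.

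In \cite[\S4]{KL22}, both theorems are formulated with the quantization of a positive contact flow in place of $T_u$, and with the cone of $T_{-\epsilon}F\to T_\epsilon F$, which differs from our fiber by a translation and a shift. To compare, choose a positive homogeneous Hamiltonian equal to $\sigma$ near $Z$. For sheaves with microsupport in $Z$, its quantization is $T_u$, by the uniqueness statement of \cite{GKS12}, and its continuation maps are the $\tau_u$.
\end{RMK}

Since a doubled sheaf is thin in the $t$-direction, it is killed by a short translation.

\begin{PROP}\label{prop:thin}
Let $0<\kappa\le a/2$. For all sufficiently small $\delta$, the map $\tau_\kappa$ is zero on $W_\delta X$ for every $X\in\scr D$.
\end{PROP}

\begin{proof}
Let $\scr V$ be the category of sheaves for which $F^{[0,(0,u)]}\to F$ is an isomorphism for all $u>0$. The maps $\tau_u$ are defined and natural on $\scr V$, and they compose as in {\sc Lem.~\ref{lem:tau}}. Membership in $\scr V$ can be tested on the circles $\{x\}\times S^1$. So $\scr V$ is closed under direct summands, and under $F\mapsto F_{A\times S^1}$ for locally closed $A\subset M$.

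If $F'\to F\to F''$ is an exact triangle in $\scr V$, with $\tau_u=0$ on $F'$ and $\tau_{u'}=0$ on $F''$, then $\tau_{u+u'}=0$ on $F$. Indeed, $\tau_{u'}:F\to T_{u'}F$ factors through $T_{u'}F'$, which is killed by a further $\tau_u$.

Put $\kappa'=\kappa/(n+1)$. The compact set $\Phi$ meets each vertical circle in a finite set. Hence there is a triangulation of $M$ such that, for small $\delta$ and each closed simplex $\Delta$, the part of $\Phi_\delta$ over $\Delta$ lies in the product of $\Delta$ with finitely many disjoint closed arcs, each of length less than $\kappa'$. The skeleta of $M$ give a filtration of $W_\delta X$ with $n+1$ graded pieces. Each piece is a direct sum of objects of $\scr V$, each supported in the product of a simplex with one such arc. On these summands $\tau_{\kappa'}$ is zero, because its source and target have disjoint supports. The previous paragraph now gives $\tau_\kappa=0$.
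\end{proof}

\section{Twisted local systems}\label{sec:twist}

In this section, we describe $\scr D$ and construct the objects to which the obstruction theory will be applied. Let $\Pic(k)$ be the space of invertible objects of the derived category $D(k)$. It has $\pi_0=\bb Z$, given by the shifts, $\pi_1=k^\times$, and no higher homotopy groups.

\begin{THM}[{\cite[Part~10]{Gu23}, \cite{Ji20,NS20}}]\label{thm:stack}
The category $\scr D$ is the category of sections of a local system of categories on $L$ with fiber $D(k)$, classified by a map $L\to B\Pic(k)$. On $\pi_1$, this map is the Maslov class, up to a universal sign. On $\pi_2$, it sends a sphere $S$ to $(-1)^{\langle w_2(L),S\rangle}\in k^\times$.
\end{THM}

For a map $h:Y\to L$, the pullback $h^*$ from $\scr D$ to the category of sections over $Y$ has a left adjoint $h_!$, computed by taking colimits over homotopy fibers.

An object of $\scr D$ of rank one is a brane structure, and need not exist. We separate the obstructions as in \cite[\S5.2]{Bo26}.

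\begin{DEF}
The \emph{primary obstruction} is the homomorphism $\pi_2L\to k^\times$ of {\sc Thm.~\ref{thm:stack}}. It vanishes if $\operatorname{char}k=2$, or if $\tilde L$ is Spin.
\end{DEF}

\begin{CONSTR}
Suppose that the primary obstruction vanishes. Then the classifying map is null-homotopic on $\tilde L$, so there is a rank-one section $\scr L$ over $\tilde L$. It is unique up to shift and isomorphism, and its automorphism group is $k^\times$. Put
\[ X_\pi:=p_!\scr L\in\scr D. \]
The pullback of $\scr L$ by a deck transformation $g$ is isomorphic to the shift of $\scr L$ by $\pm\mu(g)$. A choice of such an isomorphism gives an invertible element $e_g\in\Ext^*(X_\pi,X_\pi)$. Replacing $g$ by $g^{-1}$ in the labelling if necessary, we assume that $e_g$ has degree $\mu(g)$. After possibly passing to the opposite algebra, which does not affect the center, we have
\[ e_ge_h=\xi(g,h)\,e_{gh} \]
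for a $2$-cocycle $\xi:\pi\times\pi\to k^\times$. This is the \emph{secondary obstruction}. The $e_g$ span the twisted group algebra $k[\pi,\xi]$, graded by $\mu$.
\end{CONSTR}

\begin{PROP}\label{prop:Xpi}
If the primary obstruction vanishes, then
\[ \Ext^j(X_\pi,X_\pi)\cong\bigoplus_{i=0}^n\Hom_k\Big(H_i(\tilde L;k),\bigoplus_{\mu(g)=j-i}k\,e_g\Big). \]
If $L$ is aspherical, then $\Ext^*(X_\pi,X_\pi)$ is the graded algebra $k[\pi,\xi]$.
\end{PROP}

\begin{proof}
By adjunction, $\Hom(X_\pi,X_\pi)=\Hom(\scr L,p^*p_!\scr L)$, and $p^*p_!\scr L$ is the direct sum of the translates of $\scr L$ by all deck transformations. So this complex computes the cohomology of $\tilde L$ with constant coefficients in the graded vector space $\bigoplus_gk\,e_g$. The universal coefficient theorem gives the formula, and the $e_g$ span the term $i=0$. For aspherical $L$, the primary obstruction vanishes and there is no other term.
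\end{proof}

For the second object, take $k=\bb F_2$. Let $x$ be the inclusion of a basepoint in $L$, and put $X_\Omega:=x_!\bb F_2$.

\begin{PROP}\label{prop:Xomega}
Up to passing to the opposite algebra, $\Ext^*(X_\Omega,X_\Omega)$ is the Pontryagin ring $H_*(\Omega L;\bb F_2)$, regraded so that $H_i(\Omega_gL;\bb F_2)$ has degree $\mu(g)-i$.
\end{PROP}

\begin{proof}
Since $\bb F_2^\times$ is trivial, $\Pic(\bb F_2)$ is the discrete group $\bb Z$, and transport around a loop $g$ is the shift by $\pm\mu(g)$. By adjunction and base change,
\[ \Hom(X_\Omega,X_\Omega)=x^*x_!\bb F_2=\bigoplus_{g\in\pi}C_*(\Omega_gL;\bb F_2)[\pm\mu(g)]. \]
Composition is the multiplication of the monad $x^*x_!$, which is induced by concatenation of loops. Reversal of loops is an anti-automorphism taking $\Omega_gL$ to $\Omega_{g^{-1}}L$, so the sign can be chosen as stated.
\end{proof}

\section{Obstruction theory for doubled sheaves}\label{sec:obs}

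All of our results follow from one statement about $\scr D$, which we prove in this section.

\begin{THM}\label{thm:obs}
Let $X\in\scr D$ be nonzero, with $\Ext^{-1}(X,X)=0$. Then there is a nonzero class $o\in\Ext^2(X,X)$ with the following property. If $j$ is even and $\Ext^{j+1}(X,X)=0$, then $o$ commutes with every element of $\Ext^j(X,X)$.
\end{THM}

A doubled sheaf has two copies of $\Lambda$ in its microsupport. We will push the upper copy around the circle, by attaching further doubled sheaves. An obstruction appears whenever the upper copy has to pass through the lower one.

\subsection{Maps out of a doubled sheaf}

\begin{LEM}\label{lem:window}
Let $W=W_\delta X$, and suppose that $\tau_\kappa$ is zero on $W$. Let $G\in\scr S$ satisfy $\ms^\infty(G)\subset\Lambda_0\cup\Lambda_c$, with $0<c<a$.
\begin{enumerate}
\item[\sc i.] If $\delta+\kappa<c$, then $m_0:\Hom(W,G)\to\Hom(X,m_0G)$ is an isomorphism.
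\item[\sc ii.] If $c<\delta$ and $c+\delta+\kappa<a$, there is an exact triangle
\[ \Hom(X,m_cG)\longrightarrow\Hom(W,G)\overset{m_0}{\longrightarrow}\Hom(X,m_0G), \]
natural in $X$ and $G$.
\end{enumerate}
\end{LEM}

\begin{proof}
Apply {\sc Thm.~\ref{thm:sato}} to $V(u)=\Hom(W,T_uG)$. The critical values are $0$, $\delta$, $-c$ and $\delta-c$, modulo $a$. By naturality of $\tau_\kappa$, the map $V(u)\to V(u+\kappa)$ is zero on cohomology. Thus $V$ vanishes on any interval $[u,u')$ of length greater than $\kappa$ whose interior contains no critical value.

In case {\sc i}, the interval $[\delta-c,0)$ is of this kind. The triangle at $u=0$ therefore identifies $V(0)$ with
\[ \Hom(m_0W,m_0G)\oplus\Hom(m_\delta W,m_\delta G). \]
The first summand is $\Hom(X,m_0G)$. The second is zero, because $0<\delta<c$.

In case {\sc ii}, the critical values in $(\delta-a,0]$ are $-c$ and $0$, and $V$ vanishes on $[\delta-a,-c)$. The triangle at $u=-c$ identifies $V(-c)$ with
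\[ \Hom(m_0W,m_cG)\oplus\Hom(m_\delta W,m_{c+\delta}G)=\Hom(X,m_cG), \]
because $c<c+\delta<a$. Also $V(-c)\cong V(-\epsilon)$ for small $\epsilon>0$. Since $m_\delta G=0$, the triangle at $u=0$ is the required one. Every map used here is natural in $X$ and $G$.
\end{proof}

\subsection{Extending a doubled sheaf}
Fix $X\in\scr D$. Using {\sc Prop.~\ref{prop:thin}}, choose $\eta>0$ such that
\[ 2\eta<\delta_0,\qquad 6\eta<a,\qquad \tau_{a/2}=0\ \text{ on }W_{2\eta}X. \]
Then choose an integer $r$ so large that $\delta:=(a-2\eta)/r$ satisfies
\[ \delta<\delta_0,\qquad\tau_{\eta/2}=0\ \text{ on }W_\delta X. \]
Let $s_0<s_1<\cdots$ list the numbers
\[ \ell a+\eta+\ell'\delta,\qquad \ell\ge0,\quad 0\le\ell'\le r. \]
None of them lies in $a\bb Z$, consecutive ones are distinct mod $a$, and they take finitely many values mod $a$. A step from $s_i$ to $s_{i+1}$ is \emph{ordinary} if it stays between two consecutive multiples of $a$; it then has length $\delta$. The remaining steps, from $\ell a-\eta$ to $\ell a+\eta$, are \emph{crossings}.

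\begin{DEF}
A \emph{stage at $s_i$} is a sheaf $G\in\scr S$ with $\ms^\infty(G)\subset\Lambda_0\cup\Lambda_{s_i}$, together with identifications
\[ m_0G\cong X,\qquad m_{s_i}G\cong X[-1]. \]
An element $b\in\Ext^j(X,X)$ \emph{extends} to this stage if there is $\varphi\in\Ext^j(G,G)$ with $m_0\varphi=b$ and $m_{s_i}\varphi=b[-1]$.
\end{DEF}

By {\sc Thm.~\ref{thm:dbl}}, the sheaf $W_\eta X$ is a stage at $s_0$, and every $b$ extends to it, by $W_\eta b$.

\begin{CONSTR}\label{constr:step}
Let $G$ be a stage at $s=s_i$. Put $s'=s_{i+1}$ and $W=T_sW_{s'-s}X$, so that $m_sW=X$ and $m_{s'}W=X[-1]$. An \emph{attaching map} is a morphism $e:W\to G[1]$ with $m_se=\id_X$. Given one, define $G'$ by the exact triangle
\begin{equation}\label{eq:attach}
 G\longrightarrow G'\longrightarrow W\overset{e}{\longrightarrow}G[1].
\end{equation}
Then $\ms^\infty(G')\subset\Lambda_0\cup\Lambda_s\cup\Lambda_{s'}$. We have $m_sG'=0$, since $m_se$ is an isomorphism. Since $m_0W=0$ and $m_{s'}G=0$, the maps
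\[ m_0G\to m_0G',\qquad m_{s'}G'\to m_{s'}W \]
are isomorphisms. Thus $G'$ is a stage at $s'$.
\end{CONSTR}

\begin{PROP}\label{prop:step}
Let $G$ be a stage at $s=s_i$, and let $b\in\Ext^j(X,X)$, with $j$ even, be an element which extends to $G$.
\begin{enumerate}
\item[\sc i.] If the next step is ordinary, then an attaching map exists, and $b$ extends to $G'$.
\item[\sc ii.] If the next step is a crossing, there is a class $o(G)\in\Ext^2(X,X)$, independent of $b$, which vanishes if and only if an attaching map exists. It commutes with $b$.
\item[\sc iii.] At a crossing, if $o(G)=0$ and $\Ext^{j+1}(X,X)=0$, then $b$ extends to $G'$, for any choice of attaching map.
\end{enumerate}
\end{PROP}

\begin{proof}
We apply {\sc Lem.~\ref{lem:window}} to $T_{-s}W$ and $T_{-s}G$. The number $c$ of that lemma is the distance from $s$ up to the next multiple of $a$, and $m_cT_{-s}G=m_0G=X$.

For an ordinary step, $c\ge\eta+\delta$, so part {\sc i} of the lemma applies with $\kappa=\eta/2$. It gives isomorphisms
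\begin{equation}\label{eq:ord}
 m_s:\Ext^{l+1}(W,G)\overset{\sim}{\longrightarrow}\Ext^l(X,X),\qquad l\in\bb Z.
\end{equation}
In particular, an attaching map exists.

For a crossing, $c=\eta$ and the step has length $2\eta$. Part {\sc ii} of the lemma applies with $\kappa=a/2$, and gives exact sequences
\begin{equation}\label{eq:cross}
 \Ext^{l+1}(X,X)\longrightarrow\Ext^{l+1}(W,G)\overset{m_s}{\longrightarrow}\Ext^l(X,X)\overset{\partial}{\longrightarrow}\Ext^{l+2}(X,X).
\end{equation}
Put $o(G)=\partial(\id_X)$. By exactness, it vanishes if and only if an attaching map exists.

Now let $\varphi\in\Ext^j(G,G)$ extend $b$, and put $\psi=T_sW_{s'-s}b\in\Ext^j(W,W)$. In \eqref{eq:cross}, the source of $\partial$ is $\Ext^{l+1}(X,m_sG)$ and its target is $\Ext^{l+2}(X,m_0G)$. Naturality with respect to $\varphi$ therefore gives $\partial(b)=b\circ o(G)$. Naturality in the variable $X$ of {\sc Lem.~\ref{lem:window}} gives $\partial(b)=o(G)\circ b$. No signs appear, as $j$ is even. This proves {\sc ii}.

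Finally, let $e$ be an attaching map. The elements $\varphi\circ e$ and $e\circ\psi$ of $\Ext^{j+1}(W,G)$ are both sent to $b$ by $m_s$. For an ordinary step they are equal, by \eqref{eq:ord}. For a crossing they are equal if $\Ext^{j+1}(X,X)=0$, by \eqref{eq:cross}. In either case, $\varphi$ and $\psi$ extend to a morphism from the triangle \eqref{eq:attach} to its shift by $j$. Let $\varphi'\in\Ext^j(G',G')$ be its middle term. Applying $m_0$ and $m_{s'}$ to this morphism of triangles gives $m_0\varphi'=b$ and $m_{s'}\varphi'=b[-1]$.
\end{proof}

\subsection{Non-vanishing of an obstruction}

\begin{proof}[Proof of {\sc Thm.~\ref{thm:obs}}]
Start with $G_0=W_\eta X$, and apply {\sc Constr.~\ref{constr:step}} for as long as attaching maps exist. Suppose that the process stops at a stage $G_i$. By {\sc Prop.~\ref{prop:step}}, the next step is a crossing and $o(G_i)\ne0$. If $j$ is even and $\Ext^{j+1}(X,X)=0$, then by induction every element of $\Ext^j(X,X)$ extends to $G_i$, and so commutes with $o(G_i)$. Thus $o=o(G_i)$ has the required property.

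It remains to show that the process stops. Otherwise, we obtain a sequence $G_0\to G_1\to\cdots$, whose microsupports at infinity lie in one finite union of translates of $\Lambda$. Let $G\in\scr S$ be its colimit. Each map in the sequence is an isomorphism on $m_0$, so $m_0G\cong X$. For $c\not\equiv0$ mod $a$, we have $m_cG_i=0$ for infinitely many $i$, so $m_cG=0$. Therefore
\[ \ms^\infty(G)\subset\Lambda,\qquad m_0G\cong X\neq0. \]

Apply {\sc Thm.~\ref{thm:sato}} to $V(u)=\Hom(G,T_uG)$. The critical values are the multiples of $a$, and at each of them we have an exact sequence
\[ \Ext^{-1}(X,X)\longrightarrow H^0V(\ell a-\epsilon)\longrightarrow H^0V(\ell a). \]
The first group is zero by hypothesis. Hence $H^0V(0)\to H^0V(u)$ is injective for all $u>0$. It sends $\id_G\neq0$ to $\tau_u$, so $\tau_u$ is nonzero on $G$ for every $u$. This contradicts {\sc Prop.~\ref{prop:torsion}}.
\end{proof}

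\section{Proof of the main results}\label{sec:prf}

We now combine {\sc Thm.~\ref{thm:obs}} with the calculations of {\sc\S\ref{sec:twist}}.

\begin{proof}[Proof of {\sc Thm.~\ref{thm:main}}]
Take any field $k$, and $X=X_\pi$. By {\sc Prop.~\ref{prop:Xpi}}, the algebra $\Ext^*(X,X)$ is $k[\pi,\xi]$, which is concentrated in degrees divisible by $N_L$.

If $L$ is not orientable, then $N_L$ is odd. If $N_L\ge3$, then $\Ext^{-1}(X,X)$ and $\Ext^2(X,X)$ both vanish, contradicting {\sc Thm.~\ref{thm:obs}}. So $N_L=1$.

If $L$ is orientable, then $k[\pi,\xi]$ is concentrated in even degrees. By {\sc Thm.~\ref{thm:obs}}, it has a nonzero central element
\[ o=\sum_{\mu(g)=2}c_ge_g, \]
where the sum is finite. Conjugation by $e_h$ takes $e_g$ to a nonzero multiple of $e_{hgh^{-1}}$. So the finite set $\{g:c_g\neq0\}$ is invariant under conjugation, and the centralizer $Z(g)$ of any of its elements has finite index. The homomorphism $\mu/2:Z(g)\to\bb Z$ sends the central element $g$ to $1$. Hence
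\[ Z(g)\cong\bb Z\times\ker(\mu|_{Z(g)}). \]
The corresponding finite cover is aspherical, so it is homotopy equivalent to a product with a circle.
\end{proof}

\begin{proof}[Proof of {\sc Thm.~\ref{thm:loop}}]
Take $X=X_\Omega$. Since $\mu$ is even and the homology of $\Omega L$ is even, {\sc Prop.~\ref{prop:Xomega}} shows that $\Ext^*(X,X)$ is concentrated in even degrees. By {\sc Thm.~\ref{thm:obs}}, it has a nonzero central element of degree $2$. The component of this element on $\Omega_gL$ has homological degree $\mu(g)-2$.
\end{proof}

\begin{proof}[Proof of {\sc Thm.~\ref{thm:sum}}]
The manifold $K$ is obtained from finitely many aspherical manifolds by removing balls, and gluing the boundary spheres in pairs. There is at least one such pair. The group $\pi'=\pi_1K$ is a nontrivial free product of torsion-free groups, so each of its nontrivial conjugacy classes is infinite.

The universal cover $\tilde K$ is a tree of spaces. Its edges correspond to the lifts of the gluing spheres, and $\pi'$ acts freely on the set $E$ of edges. Each vertex space is a contractible $d$-manifold with a discrete family of open balls removed. By excision, its reduced homology is concentrated in degree $d-1$, where it is free on the boundary spheres. By Mayer--Vietoris, the reduced homology of $\tilde K$ is the cokernel of a map
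\[ \bigoplus_E\bb Z\longrightarrow\bigoplus_E\bb Z^2,\qquad 1\longmapsto(\pm1,\pm1), \]
placed in degree $d-1$. So it is free on $E$. As $\tilde K$ is simply connected, it is homotopy equivalent to a wedge of $(d-1)$-spheres indexed by $E$.

By the Bott--Samelson theorem, $H_*(\Omega\tilde K;\bb F_2)$ is the tensor algebra on classes $y_e$, $e\in E$, of degree $d-2$. Conjugation by $\gamma\in\pi'$ is an algebra automorphism. In degree $d-2$ it is the deck action on $H_{d-1}(\tilde K;\bb F_2)$, so it sends $y_e$ to $y_{\gamma e}$. Consequently, for $L=T^r\times K$, the ring $H_*(\Omega L;\bb F_2)$ has a basis
\[ t\cdot y_{e_1}\cdots y_{e_l}\cdot h,\qquad t\in\pi_1T^r,\quad l\ge0,\quad e_i\in E,\quad h\in\pi', \]
which is permuted by conjugation by $\pi'$. Since $d$ is even, all these elements have even degree, and {\sc Thm.~\ref{thm:loop}} applies.

If $l\ge1$, the orbit of a basis element is infinite, because $\pi'$ acts freely on $E$. If $l=0$ and $h\neq1$, it is infinite because the conjugacy class of $h$ is. A central element is a finite sum of basis elements, so it lies in $\bb F_2[\pi_1T^r]\subset H_0(\Omega L;\bb F_2)$. The nonzero element $z$ of {\sc Thm.~\ref{thm:loop}} is therefore a sum of elements $t\in\pi_1T^r$ with $\mu(t)=2$.
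\end{proof}

\begin{proof}[Proof of {\sc Cor.~\ref{cor:GL}}]
For $d\ge4$, {\sc Thm.~\ref{thm:sum}} shows that a multiple of the circle factor has Maslov index $2$. For $d=2$, this follows from {\sc Thm.~\ref{thm:main}}, since the nontrivial conjugacy classes in the genus-$2$ surface group are infinite. All Maslov indices are even, so the circle itself has index $\pm2$.
\end{proof}

\begin{proof}[Proof of {\sc Thm.~\ref{thm:pi2}}]
The primary obstruction vanishes, so $X_\pi$ is defined. By {\sc Thm.~\ref{thm:obs}}, one of $\Ext^{-1}(X_\pi,X_\pi)$ and $\Ext^2(X_\pi,X_\pi)$ is nonzero. By {\sc Prop.~\ref{prop:Xpi}}, there is then $i\ge0$ with $H_i(\tilde L;k)\neq0$, such that $i+1$ or $i-2$ lies in $N_L\bb Z$. We have $i\neq2$, since $H_2(\tilde L;k)=\pi_2(L)\otimes k=0$. Hence $N_L\neq0$. It follows that $\pi$ is infinite, so $\tilde L$ is not compact and $i\le n-1$. Both $i+1$ and $|i-2|$ are then between $1$ and $n$, which gives $N_L\le n$.
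\end{proof}

\section{Examples}\label{sec:ex}

In this section, we give examples to which the results apply, and others showing that some hypotheses are necessary.

\subsection{An aspherical manifold which is not Spin}
Let $\theta=2\cos(2\pi/7)$. The elements $u_1=\theta$ and $u_2=\theta^2-2$ are multiplicatively independent units of norm $1$ in $\bb Z[\theta]\cong\bb Z^3$. Under the three real embeddings, suitably ordered, their signs are $(+,-,-)$ and $(-,-,+)$. Let $S$ be the $T^3$-bundle over $T^2$ with monodromies $u_1,u_2$. It is aspherical, with
\[ \pi_1S=\bb Z[\theta]\rtimes\langle u_1,u_2\rangle. \]

The bundle $TS$ is pulled back from $T^2$, where it is the sum of a trivial plane bundle and the three real eigenline bundles. If $\alpha_1,\alpha_2\in H^1(T^2;\bb F_2)$ are dual to $u_1,u_2$, then
\[ w(TS)=(1+\alpha_2)(1+\alpha_1+\alpha_2)(1+\alpha_1)=1+\alpha_1\alpha_2. \]
The fibration has a section, so $S$ is orientable but not Spin. Flat complex line bundles on $T^2$ are trivial, so $TS\otimes\bb C$ is trivial. By the Gromov--Lees theorem, $S$ has a Lagrangian immersion in $\bb C^5$.

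Every nontrivial conjugacy class in $\pi_1S$ is infinite. For $(v,u)$ with $u\ne1$, conjugate by the lattice; for $(v,1)$ with $v\neq0$, conjugate by the units. So {\sc Thm.~\ref{thm:main}} shows that $S$ has no Lagrangian embedding in $\bb C^5$. On the other hand, $S^1\times S$ does embed in $\bb C^6$, by \cite{ALP94}. The same theorem shows that the circle factor has Maslov index $\pm2$ in every such embedding.

\subsection{A connected sum}
Let $\Sigma_2$ be the closed oriented surface of genus $2$, and put
\[ K=(\Sigma_2\times\Sigma_2)\,\#\,(S^1\times S^3)\,\#\,(S^1\times S^3). \]
This manifold is stably parallelizable with $\chi(K)=0$, so the tangent bundle and the Euler characteristic do not obstruct a Lagrangian embedding in $\bb C^4$. By {\sc Thm.~\ref{thm:sum}}, there is none.

\subsection{Necessity of the hypotheses}
For even $n\ge4$, the set
\[ \{e^{i\phi}x:\phi\in\bb R,\ x\in S^{n-1}\subset\bb R^n\} \]
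is a Lagrangian $S^1\times S^{n-1}$ with $N_L=n$. So the bound in {\sc Thm.~\ref{thm:pi2}} is attained. Here $H_*(\Omega L;\bb F_2)=\bb F_2[g^{\pm1},y]$, with $\mu(g)=n$ and $|y|=n-2$, and $z=gy$ has the form predicted by {\sc Thm.~\ref{thm:loop}}.

Ekholm, Eliashberg, Murphy and Smith \cite{EEMS13} constructed a Lagrangian $S^1\times S^2\subset\bb C^3$ with zero Maslov class. Thus the hypothesis on $\pi_2$ in {\sc Thm.~\ref{thm:pi2}} and the parity hypothesis in {\sc Thm.~\ref{thm:loop}} cannot be dropped. They also showed that $Y\#(S^1\times S^2)$ embeds in $\bb C^3$ for every closed orientable $3$-manifold $Y$, so the last assertion of {\sc Thm.~\ref{thm:sum}} fails for $d=3$.

\section{Connected sums in odd dimensions}\label{sec:odd}

We end by explaining why our argument does not reach the conjecture of Greene and Lobb for odd $d$. The generators $y_e$ then have odd degree, so $\Ext^{-1}(X_\Omega,X_\Omega)$ may be nonzero. One can use $X_\pi$ instead, whose $\Ext$ algebra is even. However, the class $o$ may then lie in the summand $i=d-1$ of {\sc Prop.~\ref{prop:Xpi}}, where it says nothing about the circle factor.

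This case contains another embedding problem. At a regular level, the reduction of $\bb C^{d+1}$ by the circle action with weights $(1,-1,0,\dots,0)$ is $\bb C^d$, and the orbits have Maslov index $0$. A Lagrangian $K\subset\bb C^d$ therefore lifts to a Lagrangian $S^1\times K\subset\bb C^{d+1}$ whose circle factor has index $0$. So the conjecture for $d=3$ would imply that $T^3\#T^3$ has no Lagrangian embedding in $\bb C^3$, which we do not know how to prove.

\begin{thebibliography}{FOOO09}

\bibitem[AI23]{AI23} T.~Asano and Y.~Ike. Sheaf quantization and intersection of rational Lagrangian immersions. \emph{Ann. Inst. Fourier} 73, 2023.

\bibitem[Au88]{Au88} M.~Audin. Fibr\'es normaux d'immersions en dimension double, points doubles d'immersions lagrangiennes et plongements totalement r\'eels. \emph{Comment. Math. Helv.} 63, 1988.

\bibitem[ALP94]{ALP94} M.~Audin, F.~Lalonde and L.~Polterovich. Symplectic rigidity: Lagrangian submanifolds. In \emph{Holomorphic curves in symplectic geometry}, Progr. Math. 117. Birkh\"auser, 1994.

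\bibitem[Bo26]{Bo26} C.~M.~Bonciocat. Real Heegaard Floer homology with integral coefficients. arXiv:2608.15027.

\bibitem[Bu10]{Bu10} L.~Buhovsky. The Maslov class of Lagrangian tori and quantum products in Floer cohomology. \emph{J. Topol. Anal.} 2, 2010.

\bibitem[CE12]{CE12} K.~Cieliebak and Y.~Eliashberg. \emph{From Stein to Weinstein and back}. Amer. Math. Soc., 2012.

\bibitem[CM18]{CM18} K.~Cieliebak and K.~Mohnke. Punctured holomorphic curves and Lagrangian embeddings. \emph{Invent. Math.} 212, 2018.

\bibitem[Da12]{Da12} M.~Damian. Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds. \emph{Comment. Math. Helv.} 87, 2012.

\bibitem[EEMS13]{EEMS13} T.~Ekholm, Y.~Eliashberg, E.~Murphy and I.~Smith. Constructing exact Lagrangian immersions with few double points. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem[Fu06]{Fu06} K.~Fukaya. Application of Floer homology of Lagrangian submanifolds to symplectic topology. In \emph{Morse theoretic methods in nonlinear analysis and in symplectic topology}. Springer, 2006.

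\bibitem[FOOO09]{FOOO09} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono. \emph{Lagrangian intersection Floer theory: anomaly and obstruction}. Amer. Math. Soc. and International Press, 2009.

\bibitem[GL24]{GL24} J.~E.~Greene and A.~Lobb. Polynomial inscriptions. arXiv:2412.09546.

\bibitem[Gu23]{Gu23} S.~Guillermou. \emph{Sheaves and symplectic geometry of cotangent bundles}. Ast\'erisque 440, 2023.

\bibitem[GKS12]{GKS12} S.~Guillermou, M.~Kashiwara and P.~Schapira. Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems. \emph{Duke Math. J.} 161, 2012.

\bibitem[IK23]{IK23} Y.~Ike and T.~Kuwagaki. Microlocal categories over Novikov rings. arXiv:2307.01561.

\bibitem[Ir20]{Ir20} K.~Irie. Chain level loop bracket and pseudo-holomorphic disks. \emph{J. Topol.} 13, 2020.

\bibitem[Ji20]{Ji20} X.~Jin. Microlocal sheaf categories and the $J$-homomorphism. arXiv:2004.14270.

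\bibitem[KS90]{KS90} M.~Kashiwara and P.~Schapira. \emph{Sheaves on manifolds}. Springer, 1990.

\bibitem[Ku23]{Ku23} C.~Kuo. Wrapped sheaves. \emph{Adv. Math.} 415, 2023.

\bibitem[KL22]{KL22} C.~Kuo and W.~Li. Spherical adjunction and Serre functor from microlocalization. arXiv:2210.06643.

\bibitem[NS20]{NS20} D.~Nadler and V.~Shende. Sheaf quantization in Weinstein symplectic manifolds. arXiv:2007.10154.

\bibitem[Po91]{Po91} L.~Polterovich. The Maslov class of the Lagrange surfaces and Gromov's pseudo-holomorphic curves. \emph{Trans. Amer. Math. Soc.} 325, 1991.

\bibitem[Re19]{Re19} S.~Rezchikov. Floer homology via twisted loop spaces. arXiv:1909.01325.

\bibitem[RS18]{RS18} M.~Robalo and P.~Schapira. A lemma for microlocal sheaf theory in the $\infty$-categorical setting. \emph{Publ. Res. Inst. Math. Sci.} 54, 2018.

\bibitem[Ta18]{Ta18} D.~Tamarkin. Microlocal condition for non-displaceability. In \emph{Algebraic and analytic microlocal analysis}. Springer, 2018.

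\bibitem[Vi90]{Vi90} C.~Viterbo. A new obstruction to embedding Lagrangian tori. \emph{Invent. Math.} 100, 1990.

\end{thebibliography}

\end{document}
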